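\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\sgn}{sgn}
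\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Signs of Hecke eigenvalues of several Siegel eigenforms]{Equidistribution of signs of Hecke eigenvalues of several Siegel eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $m$ pairwise non-proportional Siegel cuspidal eigenforms of degree two and level one, none of them a Saito--Kurokawa lift. We prove that their Hecke eigenvalues take each of the $2^m$ sign patterns on a set of primes of density $2^{-m}$. Hence two such forms whose eigenvalues have the same sign at more than half of the primes are proportional, and one half is optimal. The sign patterns are also equidistributed along the integers, along the squarefree integers, and along the powers of almost every prime. The central result is the joint Sato--Tate law for the $m$ forms. Its proof rests on a converse theorem for $\GL_n$ whose twists are cusp forms on $\Sp_{2n}$ with a fixed discrete series at infinity.
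\end{abstract}

\maketitle

\section{Introduction}

A Hecke eigenform is determined by its eigenvalues, and one would like to know how little of this information is enough. If only the signs are kept, the problem takes the following form:
\begin{equation}\label{question}
\text{\em How often can the eigenvalues of two different eigenforms agree in sign?}
\end{equation}
For elliptic newforms the first bounds are due to Kowalski, Lau, Soundararajan and Wu \cite{klsw} and to Matom\"aki \cite{mat}. For two non-CM newforms which are not twists of each other, the Sato--Tate law for pairs \cite{har,wong} shows that the signs agree at exactly half of the primes.

We study \eqref{question} in degree two. Let $\Gamma_2=\Sp_4(\Z)$, and let $S_k^\perp(\Gamma_2)$ be the orthogonal complement of the Saito--Kurokawa lifts among the Siegel cusp forms of weight $k$. For an eigenform $F$, write the eigenvalue of $T(n)$ as $\lambda_F(n)n^{k-3/2}$. The lifts have to be left out because their eigenvalues are all positive \cite{bre}.

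Let $F$ and $G$ be non-proportional eigenforms in these spaces. Kumar, Meher and Shankhadhar \cite{kms} proved that $\lambda_F(p^r)\lambda_G(p^r)$ changes sign infinitely often in $r$ for a set of primes $p$ of density $1$. They deduced that $\lambda_F(n)\lambda_G(n)<0$ on a set of integers of positive lower density, with a bound depending on $F$ and $G$. They left open the cases of squarefree and of prime indices. Gun, Kohnen and Paul \cite{gkp} had obtained a positive density of primes with opposite signs, assuming that $|\lambda_G(p)|$ stays away from zero for a proportion of the primes close to $1$. In Addanki's extension to higher level \cite{add}, this proportion has to exceed $15/16$. Kumar and Weiss \cite{kw} have excluded polynomial relations between $\lambda_F(p)$ and $\lambda_G(p)$, but such algebraic information does not control signs.

We answer \eqref{question} exactly, without hypotheses and for any number of forms. Throughout, $F_i\in S_{k_i}^\perp(\Gamma_2)$, $1\le i\le m$, are pairwise non-proportional eigenforms. Their weights are arbitrary and may coincide. Density means natural density, and we put
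$$
\mathbf s(n)=\bigl(\sgn\lambda_{F_1}(n),\dots,\sgn\lambda_{F_m}(n)\bigr).
$$

\begin{thm}\label{primes}
For every $\varepsilon\in\{\pm1\}^m$, the set of primes $p$ with $\mathbf s(p)=\varepsilon$ has density $2^{-m}$.
\end{thm}

The two theorems of \cite{kms} take the following sharp form.

\begin{thm}\label{integers}
Let $\varepsilon\in\{\pm1\}^m$.
\begin{enumerate}
\item For every $p$ in a set of primes of density $1$, the set of $r\ge0$ with $\mathbf s(p^r)=\varepsilon$ has density $2^{-m}$.
\item The set of $n\ge1$ with $\prod_i\lambda_{F_i}(n)\ne0$ has a density $\delta>0$, and the set of $n$ with $\mathbf s(n)=\varepsilon$ has density $2^{-m}\delta$. The same holds, with another $\delta>0$, if $n$ is restricted to squarefree integers.
\end{enumerate}
\end{thm}

The Satake parameters of $F_i$ at $p$ define a conjugacy class $t_{i,p}$ of the compact group $\mathrm{USp}(4)$, whose trace is $\lambda_{F_i}(p)$. Theorem \ref{primes} is a consequence of the joint Sato--Tate law.

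\begin{thm}\label{ST}
The classes $t_p=(t_{1,p},\dots,t_{m,p})$ are equidistributed with respect to the Haar measure of $\mathrm{USp}(4)^m$.
\end{thm}

The potential automorphy theorems of \cite{blggt} require distinct Hodge--Tate weights. The Galois representation of a form of weight $k$ has the consecutive weights $k-2$ and $k-1$, so the tensor product of two of them never qualifies. We get round this with a converse theorem (Theorem \ref{converse}) in which the twists $\sigma$ are cusp forms on $\Sp_{2n}$ with fixed, widely spaced weights. The product of one $F_i$ with such a $\sigma$ does have distinct weights, and we make all these products automorphic over a single number field. Rankin--Selberg theory then supplies the functional equations needed to tensor a given automorphic representation with $F_i$, and the process can be repeated (Proposition \ref{tensor}). This shows that the $t_p$ have a limiting measure with integer moments. It does not show which tensor constructions are cuspidal, so a separate argument is needed to identify the measure.

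Several ingredients are borrowed. The converse theorem uses the integrals of Gelbart and Piatetski-Shapiro \cite{gpr} and the mirabolic series of Cogdell and Piatetski-Shapiro \cite{cps}. Functional equations are recast as a summation formula as in \cite{bk,laf}, and we exploit that formula in the spirit of Hamburger's characterization of $\zeta(s)$. The congruences come from the Dwork family, following Harris, Shepherd-Barron and Taylor \cite{hsbt}. The idea of tensoring a chain of congruences with a fixed automorphic representation appears in \cite{ad}.

\begin{rmk}
The method gives no rate of convergence, and we treat level one only.
\end{rmk}

\subsection*{Applications}
The case $m=2$ of Theorems \ref{primes} and \ref{integers} gives the best possible multiplicity one theorem for signs.

\begin{cor}
Let $F\in S_{k_1}^\perp(\Gamma_2)$ and $G\in S_{k_2}^\perp(\Gamma_2)$ be eigenforms. Each of the following conditions forces $k_1=k_2$ and $F\in\C G$.
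\begin{enumerate}
\item $\lambda_F(p)\lambda_G(p)\ge0$ on a set of primes of upper density greater than $1/2$.
\item With $n$ running over all integers, or over the squarefree ones,
$$
\limsup_{x\to\infty}\frac{\#\{n\le x:\lambda_F(n)\lambda_G(n)>0\}}{\#\{n\le x:\lambda_F(n)\lambda_G(n)\ne0\}}>\frac12 .
$$
\end{enumerate}
In both cases every non-proportional pair attains the value $1/2$.
\end{cor}

\noindent{\bf Structure of the paper.}
The results we quote are collected in \S\ref{prereq}. The converse theorem and its application to tensor products are in \S\ref{technical}. We prove Theorem \ref{ST} in \S\ref{pST}, and Theorems \ref{primes} and \ref{integers} in \S\ref{psigns}.

\section{Prerequisites}\label{prereq}

\subsection{Satake parameters}
Let $\T=S^1\times S^1$ be the maximal torus of $\mathrm{USp}(4)$ and $\fW$ the Weyl group, of order $8$. For $t=(\beta_1,\beta_2)\in\T$ and $\nu\in\Z^2$ put $t^\nu=\beta_1^{\nu_1}\beta_2^{\nu_2}$. The $\fW$-invariant Laurent polynomials with integer coefficients form the polynomial ring in
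$$
\chi_4=\beta_1+\beta_1^{-1}+\beta_2+\beta_2^{-1},\qquad \chi_5=1+(\beta_1+\beta_1^{-1})(\beta_2+\beta_2^{-1}).
$$
Let $F\in S_k^\perp(\Gamma_2)$ be an eigenform. By Weissauer \cite{weissauer}, its normalized Satake parameters at $p$ are given by a point $(\beta_1,\beta_2)\in\T$, unique up to $\fW$. We fix such representatives, so that $t_p\in\T^m$. The function $\lambda_F$ is real and multiplicative, and by \cite{and}
\begin{equation}\label{hecke}
\sum_{r\ge0}\lambda_F(p^r)Y^r=(1-p^{-1}Y^2)\prod_{j=1}^2(1-\beta_jY)^{-1}(1-\beta_j^{-1}Y)^{-1}.
\end{equation}
The spin and standard transfers of $F$, which correspond to $\chi_4$ and $\chi_5$, are cuspidal on $\GL_4$ and $\GL_5$ over $\Q$ \cite{pss}.

\subsection{Galois representations}
For each prime $\ell$ fix an isomorphism $\overline\Q_\ell\simeq\C$, and let $\epsilon$ be the cyclotomic character. Attached to $F$ is a representation $\rho_F:G_\Q\to\GSp_4(\overline\Q_\ell)$ with multiplier $\epsilon^{3-2k}$. It is crystalline at $\ell$ with Hodge--Tate weights $0,k-2,k-1,2k-3$. At $p\ne\ell$ it is unramified, with Frobenius eigenvalues $p^{k-3/2}\beta_j^{\pm1}$. We write $\std\rho_F$ for its composition with $\GSp_4\to\mathrm{SO}_5$.

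The form $F$ is not an automorphic induction, as it has level one. It is not a symmetric cube, as its Hodge--Tate weights are not in arithmetic progression. So by \cite[Theorem 1.2]{weiss}, if $\ell$ is large and splits completely in the Hecke field, the image of $\bar\rho_F$ lies between $\Sp_4(\mathbb F_\ell)$ and $\GSp_4(\mathbb F_\ell)$. In particular $\std\rho_F$ then has Zariski dense image. The next lemma is a variant of results in \cite{kms,kw}.

\begin{lem}\label{generic}
If $h\neq0$ is a Laurent polynomial on $\T^m$ with integer coefficients, the primes with $h(t_p)=0$ have density $0$.
\end{lem}

\begin{proof}
Replace $h$ by the product of its transforms under $\fW^m$ and under the centre $\{\pm1\}^m$. It then comes from a non-zero regular class function on $\mathrm{SO}_5^m$. By the algebraic Chebotarev theorem \cite[Theorem 3]{raj}, it suffices to show that $\prod_i\std\rho_{F_i}$ has dense image in this connected group, for $\ell$ as above.

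If not, Goursat's lemma gives $\std\rho_{F_i}\simeq\std\rho_{F_j}$ for some $i\ne j$. Then $\rho_{F_i}$ is a twist of $\rho_{F_j}$ by a character which is crystalline at $\ell$ and unramified at the other primes, hence a power of $\epsilon$. So $F_i$ and $F_j$ have the same normalized Satake parameters at all $p\neq\ell$. This contradicts multiplicity one \cite{sch}.
\end{proof}

\subsection{Automorphy lifting and the Dwork family}\label{dwork}
We use the terminology of \cite{blggt} and the following case of its Theorem 4.2.1.

\begin{thm}\label{lifting}
Let $L$ be an imaginary CM field with $\zeta_\ell\notin L$. Let $r_1,r_2$ be regular algebraic, totally odd, polarized $\ell$-adic representations of $G_L$ of dimension $d$, where $\ell\ge2(d+1)$. Suppose that both are potentially diagonalizable above $\ell$, and that their reductions are isomorphic, have the same multiplier and are irreducible on $G_{L(\zeta_\ell)}$. If $r_1$ is automorphic of level prime to $\ell$, then $r_2$ is automorphic.
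\end{thm}

Ordinary crystalline representations are potentially diagonalizable, and so are crystalline representations of $G_{\Q_\ell}$ with weights in an interval of length $\ell-2$. The property is stable under restriction and tensor products \cite[\S1.4]{blggt}. For irreducible polarized representations, automorphy is preserved by twisting and by solvable descent, and it passes from $\Ind r$ to $r$ along a solvable CM extension \cite[\S2.2]{blggt}.

For $N\in\{4,10\}$ consider the family $\sum_{i=0}^NX_i^{N+1}=(N+1)zX_0\cdots X_N$ over the curve $z^{N+1}\ne1$. By \cite[\S1]{hsbt}, its cohomology contains symplectic lisse sheaves $V_\ell$ of rank $N$ and multiplier $\epsilon^{1-N}$ with the following properties.
\begin{itemize}
\item The fibres $V_{\ell,z}$ at an algebraic point form a compatible system with Hodge--Tate weights $0,\dots,N-1$.
\item At a place $v\nmid N+1$ with $v(z)>0$, the fibre is unramified if $v\nmid\ell$ and crystalline if $v\mid\ell$.
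\item For large primes $\ell\ne\ell'$, the geometric monodromy group modulo $\ell\ell'$ is $\Sp_N(\Z/\ell\ell'\Z)$.
\end{itemize}
As $N+1$ is prime, the Fermat fibre $V_{\ell,0}$ is induced from a Jacobi sum Hecke character of $\Q(\zeta_{N+1})$ \cite{weil}. If $\ell\equiv1\pmod{N+1}$, it is therefore a sum of characters on $G_{\Q_\ell}$. In that case $V_{\ell,z}$ is ordinary at each $v\mid\ell$ with $v(z)>0$, because it has the same Frobenius slopes as $V_{\ell,0}$.

\subsection{Generic representations of symplectic groups}\label{symplectic}
Let $K$ be a totally real field, $\A$ its adele ring and $\psi$ a non-trivial character of $\A/K$. At a finite place we use the notation $\cO_v,\fp_v,\varpi_v,q_v$. Let $H=\Sp_{2n}$, and denote the two lower blocks of $h\in H$ by $(c_h,d_h)$. The Siegel parabolic $P$ is generated by
$$
\bfm(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\qquad \bfn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\qquad(a\in\GL_n,\ b={}^tb).
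$$
Let $Z\subset\GL_n$ be the upper triangular unipotent group and $U=\{\bfm(z)\bfn(b):z\in Z\}$. The word \emph{generic} refers to the character $\psi_U=\psi(\sum_iz_{i,i+1}+b_{nn})$. Locally we write $h=u\,\bfm(a)k$ with $u\in U$, $a=\mathrm{diag}(a_1,\dots,a_n)$ and $k$ in the standard maximal compact subgroup, and we put
$$
y_i=a_i/a_{i+1}\quad(i<n),\qquad y_n=a_n,\qquad e=(0,\dots,0,1).
$$

\smallskip\noindent(a) \emph{Lifting.} A globally generic cuspidal representation $\sigma$ of $H(\A)$ has a self-dual lift $\Sigma$ to $\GL_{2n+1}(\A)$. It has the expected parameters at the real and the unramified places, and the same twisted $\gamma$-factors as $\sigma$ at every place. The exponents of each $\sigma_v$ are less than $1/2$ \cite[\S\S7, 10]{ckpss}.

\smallskip\noindent(b) \emph{A dyadic component.} The group $\GL_{2n+1}(\Q_2)$ has a self-dual simple supercuspidal representation with trivial central character \cite{ho}. By local descent \cite{jiso}, it is the lift of a generic supercuspidal representation of $H(\Q_2)$. Its parameter has Swan conductor $1$, so it remains irreducible on the inertia group.

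\smallskip\noindent(c) \emph{Decay at the real places.} Call a discrete series of $H(\R)$ \emph{$\kappa$-regular} if its infinitesimal character $(l_1,\dots,l_n)$ satisfies $l_i-l_{i+1}\ge\kappa$ and $l_n\ge\kappa$. If $\kappa$ is large in terms of $n$ and $\alpha\geq0$, its Whittaker functions satisfy
\begin{equation}\label{gauge}
|W(h)|\ll|\det a|^{\alpha}\prod_{i=1}^n\max(1,|y_i|)^{-\alpha}.
\end{equation}
Indeed, the leading exponents tend to infinity with $\kappa$ \cite{tv}. They bound Whittaker functions in the directions $y_i\to0$, while the decay as $y_i\to\infty$ is rapid \cite[\S15.2]{wal}.

\smallskip\noindent(d) \emph{Local integrals.} Let $v\nmid2$ be a finite place at which $\psi_v$ is unramified. Let $\Pi_v$ be an unramified tempered representation of $\GL_n(K_v)$, with normalized spherical $\bar\psi_v$-Whittaker function $W_{\Pi_v}$. Let $\omega$ be the Weil representation of the metaplectic cover of $H(K_v)$ on Schwartz functions on $K_v^n$, in which $\bfn(b)$ multiplies by $\bar\psi_v(xb\,{}^tx)$. Let $I(s,\Pi_v)$ be the genuine representation induced from the Whittaker model of $\Pi_v|\det|^{s-1/2}$, with the Weil factor inverse to that of $\omega$. For a section $f_s$ and a Schwartz function $\phi$, the product
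$$
[f_s,\phi](h)=f_s(h)\,(\omega(h)\phi)(e)
$$
is a function on $H(K_v)$ which transforms by $\bar\psi_U$ on the left. We normalize the spherical section $f_s^\circ$ by
\begin{equation}\label{levi}
[f_s^\circ,\phi](\bfm(a))=L(2s,\Pi_v,\mathrm{Sym}^2)\,W_{\Pi_v}(a)\,|\det a|^{s+(n+1)/2}\phi(ea).
\end{equation}

For $W$ in the Whittaker model of a generic $\sigma_v$, put $\langle\cW,W\rangle=\int_{U\backslash H}\cW\,W\,dh$. If the exponents of $\sigma_v$ are less than $1/2$, the integral $\langle[f_s,\phi],W\rangle$ converges absolutely in a neighbourhood of $\Re s\ge1/2$. For unramified data it equals $L(s,\sigma_v\times\Pi_v)$ \cite{gpr,grs}. By Kaplan \cite{kap}, the standard intertwining operator has a multiple $M_s:I(s,\Pi_v)\to I(1-s,\widetilde\Pi_v)$, rational in $q_v^{-s}$ and independent of $\sigma_v$, such that
\begin{equation}\label{localFE}
\langle[M_sf_s,\phi],W\rangle=\sigma_v(-1)^n\,\gamma(s,\sigma_v\times\Pi_v,\psi_v)\,\langle[f_s,\phi],W\rangle,
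\end{equation}
where $\gamma$ is Shahidi's factor. Taking unramified data, we see that $M_sf_s^\circ$ is the normalized spherical section of $I(1-s,\widetilde\Pi_v)$.

Finally, if $c_h$ is invertible, the Bruhat decomposition gives
\begin{equation}\label{weil}
\begin{gathered}
(\omega(h)\phi)(e)=C(h)\int_{K_v^n}\phi(x)\,\bar\psi_v(Q_h(x))\,dx,\\
Q_h(x)=x\,c_h^{-1}d_h\,{}^tx-2x\,c_h^{-1}\,{}^te,
\end{gathered}
\end{equation}
with $C(h)$ independent of $\phi$.

\subsection{Measures and polynomials on a torus}
We need two classical theorems.

\begin{thm}[Cohen \cite{cohen}]\label{cohen}
A measure on $\T$ with integer Fourier coefficients is a finite sum $\sum_jc_jt^{\nu_j}\,d_jt$, where $c_j\in\Z$ and $d_jt$ is the Haar probability measure of a closed subgroup $\T_j$.
\end{thm}

\begin{thm}[see Boyd \cite{boyd}]\label{boyd}
Let $B\ne0$ be a Laurent polynomial with integer coefficients and $\int_\T\log|B|\,dt\le0$. Then $B$ is $\pm t^\nu$ times a product of cyclotomic polynomials in monomials $t^\eta$, with each $\eta$ primitive.
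\end{thm}

\section{Technical Results}\label{technical}

We call an automorphic representation of a general linear group \emph{good} if it is an isobaric sum of unitary cuspidal representations and is tempered at almost all places.

\subsection{A converse theorem with symplectic twists}
It will be essential that the number $\kappa(n)$ below does not depend on the field.

\begin{thm}\label{converse}
For each $n\ge2$ there is a number $\kappa(n)$ with the following property. Let $K$ be totally real and $\Pi=\otimes_v\Pi_v$ an irreducible admissible representation of $\GL_n(\A)$. Let $S$ be a finite set of places, containing the real and dyadic ones, outside which $\psi_v$ is unramified and $\Pi_v$ is unramified and tempered.

Let $S_1\subset S$ consist of the real places and one finite place $\fq$. For $v\in S_1$ fix a generic representation $\sigma_v^0$ of $H(K_v)$, which is a $\kappa(n)$-regular discrete series if $v$ is real, and is supercuspidal with supercuspidal lift if $v=\fq$. Let $\mathcal F$ be the set of globally generic cuspidal representations $\sigma$ of $H(\A)$ which have these components at $S_1$ and are unramified at $S\smallsetminus S_1$.

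Suppose that for every $\sigma\in\mathcal F$, with lift $\Sigma$, and every large finite set $S'\supset S$, the functions $L^{S'}(s,\Sigma\times\Pi)$ and $L^{S'}(s,\Sigma\times\widetilde\Pi)$ are entire, grow at most exponentially in vertical strips, and satisfy
\begin{equation}\label{FE}
L^{S'}(s,\Sigma\times\Pi)=\prod_{v\in S'}\gamma(s,\Sigma_v\times\Pi_v,\psi_v)\cdot L^{S'}(1-s,\Sigma\times\widetilde\Pi).
\end{equation}
Then $\Pi$ agrees at almost all places with a good representation.
\end{thm}

\begin{proof}
We turn \eqref{FE} into a summation formula on $H$. One side will be a mirabolic series $\Theta(\xi,g)$, indexed by a vector $\xi\in K^n$. The other side will be a sum of quadratic exponentials in $\xi$. This forces $\Theta$ to be continuous in $\xi$, and its continuous extension is automorphic.

\medskip\noindent\emph{Step 1. A majorant.}
Put $C_0=3n(n+1)$. For $h\in H(\A)$, in the coordinates of \S\ref{symplectic}, let
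$$
\sH(h)=\prod_v|\det a|_v^{-1},\qquad \Xi(h)=\sH(h)^{-C_0}\prod_v\prod_{i=1}^n\max(1,|y_i|_v)^{-C_0}.
$$
Note that $\sH(h)$ is the adelic norm of the vector of $n\times n$ minors of $(c_h,d_h)$. With $\|\cdot\|$ the usual adelic norm on a group, we claim that
\begin{equation}\label{majorant}
\sum_{\gamma\in U(K)\backslash H(K)}\Xi(\gamma h)\ll\|h\|^{O(1)}.
\end{equation}
For an idele $y$ and $1\le M\le C_0-1$, the growth of Eisenstein series on $\GL_2$ gives
$$
\sum_{\xi\in K^\times}\prod_v\max(1,|\xi y|_v)^{-C_0}\ll\min(|y|^{-1},|y|^{1-C_0})\le|y|^{-M}.
$$
Use this for $y_i$ with $M=3i(i+1)/2$. The sum of $\Xi$ over the rational diagonal torus is then $\ll\prod_i|a_i|^{C_0-3i}$. The remaining sum is a Borel Eisenstein series in its range of absolute convergence, which proves \eqref{majorant}.

We shall use the constants
$$
C=4C_0+1,\qquad B=4(C+2),\qquad A^*=B+n,\qquad A=C^*(C+n+2),
$$
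where $C^*\ge1$ is defined in Step 3 in terms of $n$ and $A^*$. They depend only on $n$. Choose $\kappa(n)$ so that \eqref{gauge} holds for $\alpha=C_0+A$ and for $\alpha=C_0+A^*$.

\medskip\noindent\emph{Step 2. Test functions.}
Fix two places $v_1,v_2\notin S$, and a set $T$ of one or two places outside $S\cup\{v_1,v_2\}$. Let $X\geq2$ be a parameter. For $v\in T$ let $j_v$ be least with $q_v^{j_v}\ge X$, and let $r\geq0$ be largest with $q_{v_1}^{2C^*r}\le X$. Let $x\in\A^n$ have $x_v\in(\fp_v^{-j_v})^n$ for $v\in T$. We define functions $\cW_{v,s}$ and $\cW^*_{v,s}$ on $H(K_v)$, transforming by $\bar\psi_U$ on the left.

\emph{For $v\in S_1$}, both are the complex conjugate of a Whittaker function of $\sigma_v^0$ which is finite under the maximal compact subgroup and non-zero at $1$.

\emph{For $v\in S\smallsetminus S_1$}, write $\gamma(s,\Pi_v,\psi_v)=\mathsf A(q_v^{-s})/\mathsf B(q_v^{-s})$, with $\mathsf A$ a Laurent polynomial and $\mathsf B$ a polynomial with $\mathsf B(0)=1$. Let $z_1,\dots,z_{2n+1}$ be the Satake parameters of a variable unramified representation of $H(K_v)$. The products $\prod_i\mathsf B(z_iq_v^{-s})$ and $\prod_i\mathsf A(z_iq_v^{-s})$ define two spherical Hecke operators. Fix a non-zero right $H(\cO_v)$-invariant function, transforming by $\bar\psi_U$ and compactly supported modulo $U$. Let $\cW_{v,s}$ and $\cW^*_{v,s}$ be its images under these two operators, in this order. Since $\mathsf B(0)=1$, the first is not identically zero. Their pairings with the Whittaker model of an unramified $\sigma_v$ are related as in \eqref{localFE}.

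\emph{For $v\notin S$}, put $\cW_{v,s}=[f_{v,s},\phi_v]$ and $\cW_{v,s}^*=[M_sf_{v,s},\phi_v]$. Here $\phi_v$ is the characteristic function of $x_v+(\fp_v^{2j_v})^n$ if $v\in T$, and of $\cO_v^n$ otherwise. We take $f_{v,s}=f_s^\circ$, with two exceptions.
\begin{itemize}
\item At $v_1$, we cut $f_s^\circ$ down to the set where $d_h$ is invertible and $d_h^{-1}c_h\equiv0\pmod{\fp_{v_1}^{2r}}$. Up to a factor which is exponential in $s$, this is the right translate by $\bfm(\varpi_{v_1}^{-r})$ of the section with $r=0$. We multiply it by a non-zero polynomial in $q_{v_1}^{-s}$, independent of $r$, which makes both it and its image under $M_s$ entire.
\item At $v_2$, we cut $M_sf_s^\circ$ down to the set where $c_h$ is invertible and $c_h^{-1}d_h$ is integral. We apply $M_s^{-1}$, and again clear all poles with a non-zero polynomial.
\end{itemize}
The operator $M_s^{-1}$ is a multiple of the standard intertwining integral. Evaluating that integral on $P$ shows that $f_{v_2,s}$, like $f_{v_1,s}$, agrees on $P$ with a non-zero multiple of $f_s^\circ$ which is independent of $X$.

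Let $\cW_s$ and $\cW_s^*$ be the products of the local functions over all places.

\medskip\noindent\emph{Step 3. The summation formula.}
Let $\mathcal C$ and $\mathcal C^*$ be the vertical lines
$$
\Re s+\tfrac{n+1}2=C_0+A\qquad\text{and}\qquad\Re(1-s)+\tfrac{n+1}2=C_0+A^*,
$$
and put $\tau(h)=\prod_{v\notin T}\max(1,|a_n|_v)$. We claim that, on these respective lines,
\begin{equation}\label{pointwise}
|\cW_s|\ll X^{4C_0}\,\Xi\,(\sH\tau)^{-A},\qquad |\cW^*_s|\ll X^{4C_0+1/2}\,\Xi\,(\sH\tau)^{-A^*}.
\end{equation}

At each $v\notin T$, the function $\cW_{v,s}$ satisfies \eqref{gauge} with $\alpha=C_0+A$, uniformly in $r$. At the finite places of $S$ this holds by compactness of the support modulo $U$. Outside $S$ it holds because Whittaker functions of $\Pi_v$ are bounded and $\cW_{v,s}$ vanishes when some $|y_i|_v$ is large. The product of the constants converges, since Shintani's formula gives $|W_{\Pi_v}|\le1$ for $q_v\ge4$.

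Let $v\in T$. The maximal compact subgroup acts unitarily on the functions supported on $(\fp_v^{-2j_v})^n$ and invariant under $(\fp_v^{2j_v})^n$. Hence $|\omega(k)\phi_v|\le1$, and $|a_n|_v\ll X^2$ on the support of $\cW_{v,s}$. This costs a factor $X^{2C_0}$ for each $v\in T$, and the first bound follows.

The second bound is proved in the same way, except at $v_1$. There $M_sf_{v_1,s}$ is a scalar of size $q_{v_1}^{O(r)}$ times the translate of a fixed section by $\bfm(\varpi_{v_1}^{-r})$, and this translation changes each $|a_i|$ by a factor $q_{v_1}^{O(r)}$. So we lose at most $q_{v_1}^{C^*r}\le X^{1/2}$, for some $C^*$ depending only on $n$ and $A^*$. This defines $C^*$ and proves \eqref{pointwise}.

Let $\Gamma(s)=\prod_{v\in S_1}\sigma_v^0(-1)^n\gamma(s,\Sigma_v\times\Pi_v,\psi_v)$, where $\Sigma_v$ is the local lift of $\sigma_v^0$. The factor at $\fq$ is a monomial in $q_\fq^{-s}$, so $\Gamma$ has finitely many poles in $\Re s\le1/2$. Let $G(s)$ be $\exp(s^2)$ times a non-zero polynomial which cancels them. For $g\in\GL_n(\A)$ put $G_g(s)=G(s)|\det g|^{-s-(n+1)/2}$ and
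$$
\cW_x=\int_{\mathcal C}G_g(s)\,\cW_s\,ds,\qquad \cW_x^*=\int_{\mathcal C^*}G_g(s)\Gamma(s)\,\cW_s^*\,ds.
$$
Then, for all $h\in H(\A)$,
\begin{equation}\label{summation}
\sum_{\gamma\in U(K)\backslash H(K)}\cW_x(\gamma h)=\sum_{\gamma\in U(K)\backslash H(K)}\cW_x^*(\gamma h).
\end{equation}

Indeed, by \eqref{majorant} and \eqref{pointwise} both sides are automorphic forms. They are isotypic of type $\overline{\sigma^0_v}$ at $v\in S_1$ and spherical at $S\smallsetminus S_1$. They are cuspidal because of the place $\fq$. So it suffices to integrate them against a factorizable vector in a cuspidal representation $\sigma$ with the conjugate local components. Both integrals unfold to pairings with its Whittaker function $W$, and they vanish unless $\sigma\in\mathcal F$.

Let $\sigma\in\mathcal F$. By the hypothesis and by \S\ref{symplectic}(a),(d), the pairing $\langle\cW_s,W\rangle$ continues holomorphically to $\Re s\ge1/2$, and $\langle\cW_s^*,W\rangle$ to $\Re s\le1/2$, with at most exponential growth. By \eqref{localFE}, \eqref{FE} and $\prod_v\sigma_v(-1)=1$, we have $\langle\cW_s,W\rangle=\Gamma(s)\langle\cW_s^*,W\rangle$. Moving both contours to $\Re s=1/2$ proves \eqref{summation}.

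\smallskip
Let $\A^T$ denote the adeles away from $T$, and fix a compact set $\Omega\subset(\A^T)^n$. From now on implied constants are independent of $X$, $x$ and $g$, and we assume that $X\ge X_0(g)=c\|g\|^c$ with $c$ sufficiently large. Then, with $h=\gamma\,\bfm(g)$,
\begin{equation}\label{sums}
\sum_\gamma|\cW_x(h)|\,(\sH\tau)(h)^{A}\le X^C,\qquad \sum_\gamma|\cW^*_x(h)|\,(\sH\tau)(h)^{A^*}\le X^C.
\end{equation}
In Steps 4 and 5 we evaluate \eqref{summation} at $\bfm(g)$, for $x=\xi g$ with $\xi\in K^n$ and $x^T\in\Omega$.

\medskip\noindent\emph{Step 4. The left side.}
For $y\in(\A^T)^n$ put $\hgt(y)=\prod_{v\notin T}\max(1,|y|_v)$, with the Euclidean norm at the real places and the maximum norm elsewhere. We have $\hgt(y+y')\ll\hgt(y)\hgt(y')$. By the product formula,
\begin{equation}\label{product}
\hgt(\eta g)\prod_{v\in T}|\eta g|_v\gg\|g\|^{-O(1)}\qquad(0\ne\eta\in K^n).
\end{equation}

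Suppose that some $\gamma\notin P(K)$ contributes. By the support at $v_1$, the rational matrix $d_\gamma^{-1}c_\gamma$ has a non-zero entry of $v_1$-adic size $\ll q_{v_1}^{-2r}\|g\|^{O(1)}$. Up to sign, this entry is a quotient of two minors of $(c_\gamma,d_\gamma)$. Hence $\sH(\gamma\bfm(g))\gg X^{1/C^*}\|g\|^{-O(1)}$, and by \eqref{sums} these terms contribute $O(X^{-n-1})$.

The other terms are indexed by $Z(K)\backslash\GL_n(K)$. For $a\in\GL_n(K)g$ we have $|\det a|=|\det g|$, so \eqref{levi} gives
$$
\cW_x(\bfm(a))=\sW(a)\prod_{v\notin S}\phi_v(ea_v),\qquad \sW(a)=\sW_S(a_S)\prod_{v\notin S}W_{\Pi_v}(a_v).
$$
Here
$$
\sW_S(a_S)=\int_{\mathcal C}G(s)\,b(s)\prod_{v\in S}\cW_{v,s}(\bfm(a_v))|\det a_v|_v^{-s-(n+1)/2}\,ds,
$$
for a non-zero holomorphic function $b(s)$ which is bounded on $\mathcal C$. The function $\sW$ does not depend on $T$, $X$, $x$ or $g$. It is not zero: for suitable finite components, $\sW_S$ is the product of the real Whittaker functions with a non-zero real analytic function of $|\det a|_\infty$.

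If $\xi g$ is integral outside $S\cup T$, put
$$
\Theta_T(\xi,g)=\sum_{\substack{\gamma\in Z(K)\backslash\GL_n(K)\\ e\gamma=\xi}}\sW(\gamma g),
$$
and put $\Theta_T(\xi,g)=0$ otherwise. The series converges absolutely by \eqref{sums}. The terms under consideration add up to $\sum\Theta_T(\xi',g)$, taken over those $\xi'$ with $(\xi'-\xi)g_v\equiv0\pmod{\fp_v^{2j_v}}$ for $v\in T$. If $\xi'\ne\xi$, then \eqref{product} gives $\hgt(\xi'g)\ge X$. As $\tau(\bfm(a))=\hgt(ea)$, the bound \eqref{sums} applies again. So the left side of \eqref{summation} is $\Theta_T(\xi,g)+O(X^{-n-1})$.

\medskip\noindent\emph{Step 5. The right side.}
By the support at $v_2$, only those $h=\gamma\bfm(g)$ with $c_h$ invertible contribute. For the local decomposition $h=u\,\bfm(a)k$ put $\delta_v=|\det c_k|_v^{-1}\ge1$, and let $\delta(h)=\prod_v\delta_v$. Then
$$
c_h^{-1}d_h=c_k^{-1}d_k,\qquad c_h^{-1}\,{}^te=a_n\,c_k^{-1}\,{}^te,\qquad \delta(h)=\sH(h)|\det g|^{-1}.
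$$
Thus the entries of $c_h^{-1}d_h$ have size at most $\delta_v$, and those of $c_h^{-1}\,{}^te$ have size at most $\delta_v|a_n|_v$.

Suppose that $\delta(h)\le X$, and let $v\in T$. For $y\in(\fp_v^{2j_v})^n$, the cross term $2x_vc_h^{-1}d_h\,{}^ty$ lies in $\cO_v$. Hence \eqref{weil} gives
$$
\cW_x^*(h)=\cW_0^*(h)\prod_{v\in T}\bar\psi_v(Q_h(x_v)),
$$
where $\cW_0^*$ is the function for $x=0$. Now $Q_h(x)=Q_\gamma(\xi)$ lies in $K$. So the last product equals $\psi^T(Q_h(x^T))$, where $\psi^T=\prod_{v\notin T}\psi_v$. Accordingly we define, for all $y\in(\A^T)^n$,
$$
w_X(y,g)=\sum_{\gamma\in U(K)\backslash H(K)}\cW_0^*(\gamma\bfm(g))\,\psi^T\bigl(Q_{\gamma\bfm(g)}(y)\bigr).
$$
This is a continuous function of $(y,g)$, bounded by $X^C$. By \eqref{sums}, the terms with $\delta(h)>X$ contribute $O(X^{-n-1})$, both here and in \eqref{summation}. Together with Step 4 this gives
\begin{equation}\label{approx}
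\Theta_T(\xi,g)=w_X((\xi g)^T,g)+O(X^{-n-1})\qquad\text{if }(\xi g)^T\in\Lambda_X\cap\Omega.
\end{equation}
Here $\Lambda_X$ is the lattice in $(\A^T)^n$ consisting of the $(\xi g)^T$ with $\xi\in K^n$ and $\xi g_v\in(\fp_v^{-j_v})^n$ for $v\in T$.

\medskip\noindent\emph{Step 6. Passage to the limit.}
For a compactly supported continuous function $f$ on $(\A^T)^n$, put $\|f\|_B=\int|\widehat f(y)|\hgt(y)^B\,dy$. Let $\chi$ be a smooth factorizable function supported in $\Omega$. We claim that
$$
\|\chi\cdot\psi^T(Q_h)\|_B\ll(\delta(h)\tau(h))^{B+n}.
$$
Indeed, put $Y_v=\delta_v\max(1,|a_n|_v)$. At almost every place the local Fourier transform is bounded by $1$ and supported in $|y|_v\le Y_v$. At the other finite places this holds up to constants. At the real places the transform is $\ll(1+|y|_v/Y_v)^{-B-n-1}$. This proves the claim. Since $A^*=B+n$, it follows from \eqref{sums} that
\begin{equation}\label{sobolev}
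\|\chi w_X\|_B\le X^{C+1}.
\end{equation}

The dual lattice $\Lambda_X^\perp$ consists of the $y^T$ with $y\in K^n\,{}^tg^{-1}$ and $y_v\in(\fp_v^{j_v})^n$ for $v\in T$. By \eqref{product}, its non-zero points have height $\gg X\|g\|^{-O(1)}$. So the translates of $\mathcal B=\{\hgt\le X^{1/4}\}$ by $\Lambda_X^\perp$ are disjoint. Also $\mathrm{vol}(\mathcal B)\ll X^n$, because $\hgt^{-n-2}$ is integrable. If $f$ is supported in $\Omega$ and $\|f\|_B<\infty$, Poisson summation gives, for almost all $y$,
$$
\Bigl|\sum_{\eta\in\Lambda_X^\perp}\widehat f(y+\eta)\Bigr|\le\mathrm{covol}(\Lambda_X)\,\#(\Lambda_X\cap\Omega)\,\sup_{\Lambda_X}|f|\ll\sup_{\Lambda_X}|f|.
$$
The last step is Poisson summation for a smooth majorant of $\Omega$. Integrating over $y\in\mathcal B$ bounds $\int_{\mathcal B}|\widehat f|$ by $O(X^n\sup_{\Lambda_X}|f|)$ plus the integral of $|\widehat f|$ outside $\mathcal B$. Therefore
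$$
\sup|f|\le\int|\widehat f|\ll X^n\sup_{\Lambda_X}|f|+X^{-B/4}\|f\|_B.
$$

Take $f=\chi\cdot(w_{2X}-w_X)$. Since $\Lambda_X\subset\Lambda_{2X}$, the estimates \eqref{approx} and \eqref{sobolev} give $\sup|f|\ll X^{-1}$. As $\Omega$ and $\chi$ are arbitrary, $w_{2^j}$ converges locally uniformly in $(y,g)$ to a continuous function $w_T$. Comparing with a power of $2$ near $X_0(g)$, we get $w_T(y,g)\ll\|g\|^{O(1)}$ for fixed $y$. By \eqref{approx},
\begin{equation}\label{extension}
w_T((\xi g)^T,g)=\Theta_T(\xi,g)\qquad\text{for all }\xi\in K^n,\ g\in\GL_n(\A).
\end{equation}

\medskip\noindent\emph{Step 7. A Hecke eigenfunction.}
By strong approximation the points $(\xi g)^T$ are dense in $(\A^T)^n$. So \eqref{extension} has three consequences.
\begin{itemize}
\item $w_T(y,\gamma g)=w_T(y,g)$ for $\gamma\in\GL_n(K)$, because $\Theta_T(\xi\gamma^{-1},\gamma g)=\Theta_T(\xi,g)$.
\item For $v\in T$, the function $w_T(y,\cdot)$ is spherical at $v$, with the Hecke eigenvalues of $\Pi_v$. Indeed this is true of $\Theta_T(\xi,\cdot)$, and $(\xi g)^T$ does not depend on $g_v$.
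\item $w_{\{v_0\}}(y,g)=w_{\{v_0,v\}}(y^{v},g)$ if $y_v\in\cO_v^n$, where $y^v$ omits the component at $v$.
\end{itemize}
Fix $v_0\notin S\cup\{v_1,v_2\}$ and $g_0\in\prod_{v\in S}\GL_n(K_v)$ with $\sW(g_0)\ne0$. Put $\Phi(g)=w_{\{v_0\}}((eg_0)^{v_0},g)$. This is a continuous function of moderate growth on $\GL_n(K)\backslash\GL_n(\A)$, with the Hecke eigenvalues of $\Pi_v$ at almost all $v$. For $z\in Z(\A)$, \eqref{extension} shows that $\Phi(zg_0)$ is the mirabolic series $\Theta_{\{v_0\}}(e,zg_0)$. Its Whittaker coefficient is $\sW(g_0)$, by the formal computation in \cite[\S6]{cps}. Hence $\Phi\ne0$.

\medskip\noindent\emph{Step 8. Conclusion.}
By a lemma of Langlands \cite[I.3.4]{mw}, some constant term of $\Phi$ is not orthogonal to cusp forms. So there are a standard parabolic with Levi $L=\prod_{i=1}^d\GL_{n_i}$, an element $g_1$, and a form $\varphi$ in a unitary cuspidal representation $\otimes_i\pi_i$ of $L(\A)$ trivial on the split component $A_L\simeq\R^d$, such that
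$$
J(a)=\int_{L(K)\backslash L(\A)^1}\Phi_L(alg_1)\overline{\varphi(l)}\,dl\qquad(a\in A_L)
$$
is not identically zero. Here $\Phi_L$ is the normalized constant term.

Let $z_{i,j}$ be the Satake parameters of $\pi_{i,v}$, and let $D_{i,v}$ be the translation of $A_L$ which divides the $i$-th determinant norm by $q_v$. For almost all $v$, the Hecke relations say that $J$ is annihilated by the coefficients of the polynomial
$$
\prod_{i,j}(Y-z_{i,j}D_{i,v})-\det(Y-t_{\Pi_v}),
$$
where $t_{\Pi_v}$ is the Satake parameter of $\Pi_v$. Substituting $Y=z_{i,1}D_{i,v}$ shows that $J$ is finite under each $D_{i,v}$.

The translations at two places of different residue characteristics generate a dense subgroup of $A_L$. So the translates of the continuous function $J$ span a finite dimensional space. This space contains a character $\prod_i|\det|^{s_i}$, which satisfies the same relations. Thus $\boxplus_i\pi_i|\det|^{s_i}$ agrees with $\Pi$ almost everywhere. Temperedness forces $\Re s_i=0$.
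\end{proof}

\subsection{Potential automorphy of tensor products}

\begin{prop}\label{tensor}
Let $D\ge1$ and let $K_0$ be a finite Galois extension of $\Q$. There is a totally real finite Galois extension $K/\Q$, linearly disjoint from $K_0$, with the following property. Let $K'\subset K$ be a subfield with $K/K'$ solvable, let $\pi$ be a good representation of $\GL_d$ over $K'$ with $d\le D$, and let $\eta$ be the spin or standard transfer of some $F_i$. Then there is a good representation over $K'$ whose parameter at almost every place is the tensor product of the parameters of $\pi$ and $\eta$.
\end{prop}

\begin{proof}
\emph{Step 1. Choice of two primes.}
Let $E=\Q(\sqrt{-7})$. Let $\theta$ be a power of the Hecke character of $E$ attached to an elliptic curve of conductor $49$, with an odd exponent larger than every $2k_i$. The representations
$$
\rho_{F_i}\qquad\text{and}\qquad\std\rho_{F_i}\otimes\Ind_E^\Q\theta
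$$
are symplectic, of dimension $N=4$ and $N=10$ respectively. They are unramified at $2$ and have distinct Hodge--Tate weights, and their multipliers are odd powers of $\epsilon$. Let $\varrho$ run over their $2m$ Tate twists with multiplier $\epsilon^{1-N}$.

Choose an integer $\kappa\ge10$ which exceeds $\kappa(n)$ for all $n\le5D$, and exceeds all differences of Hodge--Tate weights of each $\varrho$. For each such $n$ we shall use the generic discrete series with infinitesimal character $(n\kappa,\dots,2\kappa,\kappa)$, and the dyadic representation of \S\ref{symplectic}(b).

Now choose primes $\ell\ne\ell'$ which are large in terms of all these data, and which split completely in the Hecke fields and in $\Q(\zeta_5,\zeta_7,\zeta_{11})$. Let $\bar\varrho$ be the reduction of $\varrho$ modulo $\ell$. It takes values in $\GSp_N(\mathbb F_\ell)$.

We claim that $\bar\varrho$ is absolutely irreducible over $\Q(\zeta_\ell)$, and $\bar V_{\ell',0}$ over $\Q(\zeta_{\ell'})$. Consider the quotient of two distinct conjugates of the character from which $\bar V_{\ell',0}$ is induced. On the inertia groups at two complex conjugate places above $\ell'$, it restricts to $\bar\epsilon^{\,j}$ and $\bar\epsilon^{\,-j}$, with $j\ne0$ bounded. So it is not a power of $\bar\epsilon$, and Mackey's criterion applies. The same argument treats $\Ind\bar\theta$. The claim for $\bar\varrho$ follows, since the image of $\bar\rho_{F_i}$ still contains the perfect group $\Sp_4(\mathbb F_\ell)$ over any solvable extension.

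Let $K_1$ be the field generated by $\zeta_{\ell\ell'}$ and the fixed fields of the kernels of all these residual representations.

\medskip\noindent\emph{Step 2. Choice of $K$.}
For each $\varrho$, let $\mathcal T_\varrho/\Q$ be the cover of the base of the Dwork family which classifies symplectic isomorphisms
\begin{equation}\label{congruence}
\bar V_{\ell,z}\simeq\bar\varrho,\qquad\bar V_{\ell',z}\simeq\bar V_{\ell',0}.
\end{equation}
It is geometrically connected by \S\ref{dwork}. It has real points, since involutions with multiplier $-1$ form a single class under the symplectic group. Its fibre over $z=0$ is unramified at $2$.

By \cite[Lemma 4.1.2]{cht}, there is a totally real solvable Galois extension $M/\Q$, unramified at $2$ and linearly disjoint from $K_1$, such that these fibres split over its completions above $2,\ell,\ell'$. Apply the theorem of Moret-Bailly \cite[Proposition 2.1]{hsbt} to $\prod_\varrho\mathrm{Res}_{M/\Q}(\mathcal T_\varrho\times M)$. We obtain a totally real Galois extension $K/\Q$, linearly disjoint from $K_0K_1M$, in which $2,\ell,\ell'$ split completely. We also obtain, for each $\varrho$, a point $z\in KM$ which satisfies \eqref{congruence} over $KM$ and has positive valuation at all places above $2\ell\ell'$.

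Let $L$ be the compositum of $KM$ with an imaginary quadratic field which is unramified at $2$ and not contained in $KMK_1$. Then $L$ is linearly disjoint from $K_1$, unramified at $2$, and solvable and Galois over $K'$.

\medskip\noindent\emph{Step 3. Automorphy of the twists.}
Let $\rho$ be the Galois representation of $\eta$, and $\varrho$ the corresponding representation of Step 1. Put $n=d\dim\rho$. For each place $v$ of $K'$, let $\Pi_v$ be the representation of $\GL_n(K'_v)$ whose parameter is the tensor product of those of $\pi$ and $\eta$. In Theorem \ref{converse}, over $K'$, take $S$ to contain the places above $\ell\ell'$, take $\fq\mid2$, and use the local components chosen in Step 1.

Let $\sigma\in\mathcal F$. Its lift $\Sigma$ is cuspidal, because $\Sigma_\fq$ is supercuspidal, and it is regular algebraic and self-dual. By \cite[Theorem 2.1.1]{blggt} it has a compatible system $r_\Sigma$ of orthogonal representations, with Hodge--Tate weights $0,\pm\kappa,\dots,\pm n\kappa$.

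The $\ell$-adic member is crystalline above $\ell$, where the completions of $K'$ equal $\Q_\ell$. As $\ell$ was chosen after $\kappa$, it is potentially diagonalizable. The inertia group at $\fq$ acts on it irreducibly, through a finite group of order prime to $\ell$, and so acts irreducibly on its reduction. The same holds for $\ell'$.

This inertia group acts trivially on $\bar\varrho$. Hence every subrepresentation of $\bar\varrho\otimes\bar r_\Sigma$ over $L(\zeta_\ell)$ has the form $V'\otimes\bar r_\Sigma$, with $V'$ stable. So $\bar\varrho\otimes\bar r_\Sigma$ is irreducible over $L(\zeta_\ell)$. Likewise $\bar V_{\ell',0}\otimes\bar r_\Sigma$ is irreducible over $L(\zeta_{\ell'})$.

Consider, over $L$, the four representations
$$
V_{\ell',0}\otimes r_\Sigma,\qquad V_{\ell',z}\otimes r_\Sigma,\qquad V_{\ell,z}\otimes r_\Sigma,\qquad\varrho\otimes r_\Sigma.
$$
They are regular by the choice of $\kappa$, and potentially diagonalizable by \S\ref{dwork}. They are totally odd and polarized, being symplectic with multiplier $\epsilon^{1-N}$ over $KM$. The first is automorphic of level prime to $\ell'$, by solvable base change and cyclic automorphic induction \cite{ac}. By \eqref{congruence} and Theorem \ref{lifting}, the second is automorphic. The third lies in the same compatible system, and the level is prime to $\ell$ because the second is unramified above $\ell$. A second application of Theorem \ref{lifting} shows that the fourth is automorphic.

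We descend to $K'$. If $N=10$, we also remove the induction from $K'E$ and the twist by $\theta$, as recalled in \S\ref{dwork}. Thus $\rho\otimes r_\Sigma$ comes from a cuspidal representation over $K'$. Let $\Sigma'$ be its unitary normalization.

\medskip\noindent\emph{Step 4. Conclusion.}
At every place, the parameter of $\Sigma'$ is the tensor product of those of $\eta$ and $\Sigma$. At the finite places this is local-global compatibility, applied to varying members of the compatible system. At the real places the parameter is determined by the Hodge--Tate weights and the central character. Therefore
$$
L^{S'}(s,\Sigma\times\Pi)=L^{S'}(s,\Sigma'\times\pi),
$$
and the local $\gamma$-factors agree. Every cuspidal summand of $\pi$ has smaller rank than $\Sigma'$. So this Rankin--Selberg $L$-function and its dual are entire and satisfy \eqref{FE}, and they have the required growth by \cite{gs}. Theorem \ref{converse} completes the proof.
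\end{proof}

\section{Proof of Theorem \ref{ST}}\label{pST}

\subsection{The limiting measure}
Let $R$ be the ring of $\fW^m$-invariant Laurent polynomials on $\T^m$ with integer coefficients. Its elements are real valued. A \emph{word} of length $d$ is a product of $d$ of the generators $\chi_4(t_i),\chi_5(t_i)$. Let $R_D$ be the span of the words of length at most $D$. For a place $v\mid p$ of a number field, with residue degree $j$, put $t_v=t_p^j$.

Call $K$ \emph{$D$-admissible} if it has the property of Proposition \ref{tensor} for ranks up to $5^D$. Over such a $K$, or over any of the subfields $K'$, let $\cL$ be the free abelian group on the good cuspidal representations, taken as an orthonormal basis. For $x\in\cL$ let $x(v)$ be the trace of its Satake parameter. By \cite{js,sha},
\begin{equation}\label{inner}
\langle x,y\rangle=\lim_{s\to1^+}\Bigl(\log\frac1{s-1}\Bigr)^{-1}\sum_vx(v)\overline{y(v)}\,q_v^{-s}.
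\end{equation}
In particular $x$ is determined by the values $x(v)$.

Repeated use of Proposition \ref{tensor} attaches a good representation to each word of length at most $D$. This gives a linear map $R_D\to\cL$ with $f(v)=f(t_v)$ for almost all $v$. Let $I_d$ be the set of cuspidal summands of the words of length at most $d$. We record three facts.
\begin{enumerate}
\item[(A)] If $\pi\in I_d$, $f\in R_{d'}$ and $d+d'\le D$, then $f(t_v)\pi(v)$ is the trace of an element $f\pi$ in the span of $I_{d+d'}$. This follows from Proposition \ref{tensor}, applied to each summand of a word containing $\pi$.
\item[(B)] If $f\ne0$ and $fx=0$, then $x=0$. This follows from Lemma \ref{generic} and \eqref{inner}.
\item[(C)] If $\pi$ is a summand of a word, then for almost all $v$ we have $\pi(v)=\phi(t_v)$, where $\phi$ is one of the finitely many partial sums of the monomials of that word.
\end{enumerate}

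\begin{lem}\label{limit}
There is a $\fW^m$-invariant probability measure $\mu$ on $\T^m$ such that, for $f\in R$, the mean value of $f(t_p)$ over the primes is $\int f\,d\mu$, and this number is an integer. For every $D$ there is a $D$-admissible $K$ over which $R_D\to\cL$ preserves the inner product of $L^2(\mu)$.
\end{lem}

\begin{proof}
Let $f$ be a word of length at most $2D$, let $K$ be $2D$-admissible, and let $\vartheta$ be an irreducible character of $\mathrm{Gal}(K/\Q)$. By Brauer's theorem, $\vartheta$ is an integer combination of characters induced from abelian characters $\xi$ over subfields $K'$ with $K/K'$ solvable.

Over $K'$, no summand of $f\otimes\xi$ is of the form $|\cdot|^{iu}$ with $u\ne0$. Otherwise $p^{iu}$ would be algebraic for almost all $p$, contrary to the six exponentials theorem \cite{lang}. Standard $L$-functions do not vanish on $\Re s=1$ \cite{sha}. So the mean value of $f(t_v)\xi(v)$ exists, and equals the multiplicity of the trivial summand. Hence the mean value $c(f,\vartheta)$ of $f(t_p)\vartheta(\mathrm{Frob}_p)$ exists and is an integer. The case $\vartheta=1$ and the Stone--Weierstrass theorem give $\mu$.

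Now let $K$ vary. By the Chebotarev theorem and Bessel's inequality, $\sum_\vartheta c(f,\vartheta)^2\le\sup|f|^2$. So only finitely many $\vartheta$ have $c(f,\vartheta)\ne0$ for some word of length at most $2D$. Choose $K$ linearly disjoint from the compositum of their fields. The mean value of $f(t_v)$ over $K$ is then $\sum_\vartheta\vartheta(1)c(f,\vartheta)=c(f,1)$, as required.
\end{proof}

In the next three subsections $m=1$. By \eqref{inner} over $\Q$ and the cuspidality of the two transfers,
\begin{equation}\label{moments}
\int\chi_4^2\,d\mu=\int\chi_5^2\,d\mu=1.
\end{equation}
For $\nu\in\Z^2$ put $s_\nu=\sum_{w\in\fW}t^{w\nu}\in R$. Since $|s_\nu|\le8$, its image in $\cL$ has at most $64$ summands, with coefficients in $[-8,8]$.

\subsection{Absolute continuity}

\begin{lem}\label{ac}
We have $8\mu=\mathsf P\,dt$, where $\mathsf P$ is a Laurent polynomial with integer coefficients.
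\end{lem}

\begin{proof}
The Fourier coefficients $\int s_\nu\,d\mu$ of $8\mu$ are integers, so Theorem \ref{cohen} applies. It remains to show that $\mu(\{t^\nu=1\})=0$ for $\nu\ne0$. Suppose not. Replacing $\nu$ by a multiple, we may assume that on each subgroup $\T_j$ of that theorem, each character $t^{w\nu}$ is trivial or of infinite order. Then, as $k\to\infty$, the functions $s_{k\nu}$ converge weakly in $L^2(\mu)$ to
$$
z=\sum_{w\in\fW}\mathbf 1_{\{t^{w\nu}=1\}}\ne0.
$$
Choose a subsequence $x_1,x_2,\dots$ with $|\langle x_i-z,x_j-z\rangle|\le2^{-j}$ for $i<j$. The average of any $J$ of its terms is $z+O(J^{-1/2})$. The element $f=\prod_w(1-t^{w\nu})$ of $R$ is non-zero, and $fz=0$.

Fix a large $J$. By the sunflower lemma \cite{er} there is a number $J'$ such that among any $J'$ sets of size at most $64$, there are $J$ whose pairwise intersections all coincide. Take $K$ as in Lemma \ref{limit}, with $D$ larger than the degrees of $fx_1,\dots,fx_{J'}$. Regard each $x_i\in\cL$ as a set of pairs (summand, coefficient), and select $J$ of these sets as above. Let $x\in\cL$ be their common part and $\bar x$ their average. Each summand occurs in at most $16$ of the differences $x_i-x$, so $\|\bar x-x\|\ll J^{-1/2}$.

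It follows that $\|fx\|\le\|f\bar x\|+O(J^{-1/2})\ll J^{-1/2}$, with constants independent of $J$ and $K$. By (A), $\|fx\|^2$ is an integer. So $fx=0$ when $J$ is large, and then $x=0$ by (B). Hence $\|z\|\ll J^{-1/2}$ for all large $J$, a contradiction.
\end{proof}

\subsection{Counting cuspidal summands}
Let $\Lambda_n=\{\nu\in\Z^2:n\ge\nu_1\ge\nu_2\ge0\}$. The sums of the monomials in the orbits $\fW\nu$, for $\nu\in\Lambda_n$, form a basis of $R_n$. For a Laurent polynomial $B$, let $N(B)$ be the sum of the squares of its coefficients. The Newton polygons of $\chi_4$ and $\chi_5$ are squares, with edges parallel to the diagonals and to the axes respectively.

\begin{lem}\label{unimodular}
For every $d$, the lattice $R_d\subset L^2(\mu)$ has Gram determinant $1$.
\end{lem}

\begin{proof}
Every Laurent polynomial $B\ne0$ with integer coefficients satisfies
\begin{equation}\label{nine}
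N(B\chi_4)+N(B\chi_5)\ge9.
\end{equation}
Indeed, each product has a Newton polygon with at least four vertices. If both have exactly four, then any edge of the polygon of $B$ is parallel both to a diagonal and to an axis. So $B$ has a single term, and then $N(B\chi_5)\ge5$.

Let $n$ be large, and take $K$ as in Lemma \ref{limit} with $D=n+1$. Discard from $I_n$ the summands of those $s_\nu$, $\nu\in\Lambda_{n+1}$, for which $\nu$ lies within distance $3$ of the boundary of the triangle $\Lambda_n$. There are $O(n)$ of them. For each remaining $\pi$, the polynomial $B_\pi=\sum_{\nu\in\Lambda_n}\langle s_\nu,\pi\rangle t^\nu$ is non-zero. If $\chi=\sum_\eta c_\eta t^\eta$ is $\chi_4$ or $\chi_5$, then $s_\nu\chi=\sum_\eta c_\eta s_{\nu-\eta}$, and therefore
$$
B_\pi\chi=\sum_{\nu\in\Lambda_n}\langle s_\nu\chi,\pi\rangle\,t^\nu.
$$
By Lemma \ref{ac} and \eqref{moments}, $\|s_\nu\chi\|^2=8$ unless $\nu$ is within a bounded distance of a wall. Summing \eqref{nine} over $\pi$, we obtain
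$$
9\,|I_n|\le\sum_{\nu\in\Lambda_n}\bigl(\|s_\nu\chi_4\|^2+\|s_\nu\chi_5\|^2\bigr)+O(n)=16\,|\Lambda_n|+O(n),
$$
with constants independent of $K$. Thus $|I_n|<2|\Lambda_{n-d}|$ if $n$ is large enough.

Let $\pi\in I_d$. By (A), the map $(f,g)\mapsto f\pi-g$ sends $R_{n-d}\oplus R_{n-d}$ to a lattice of smaller rank. So $f\pi=g$ for some $(f,g)\neq(0,0)$, and $f\ne0$ by (B). By (C) and Lemma \ref{generic}, one of the partial sums $\phi$ satisfies $f\phi=g$ identically. Then $\phi$ is $\fW$-invariant, so it lies in $R_d$, and $\pi=\phi$ by (B). Hence $R_d$ maps isometrically onto the lattice with orthonormal basis $I_d$.
\end{proof}

\subsection{Identification of the measure}
Consider multiplication by $\mathsf P$, compressed to the subspace $R_d\otimes\C$ of $L^2(dt)$. By Lemma \ref{unimodular} its determinant is $\prod_{\nu\in\Lambda_d}8/|\fW\nu|=\exp(O(d))$. As in the proof of Szeg\H{o}'s limit theorem, we apply Jensen's inequality to an orthonormal basis of eigenvectors. This gives
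$$
\int_\T k_d\log\mathsf P\,dt\le O(d),\qquad k_d=\sum_{\nu\in\Lambda_d}\frac{s_\nu^2}{N(s_\nu)}.
$$
The functions $k_d/|\Lambda_d|$ are bounded by $8$ and have mean $1$, and their other Fourier coefficients are $O(1/d)$. As $\log\mathsf P$ is integrable, we conclude that $\int\log\mathsf P\,dt\le0$.

By Theorem \ref{boyd}, $\mathsf P$ is, up to a unit, a product of cyclotomic polynomials in primitive monomials $t^\eta$. Each of these vanishes simply along curves in $\T$. Since $\mathsf P\ge0$, each occurs to an even power. Hence $\mathsf P=\pm\Delta^2$, where $\Delta$ is a product of such factors and of a monomial with exponent in $\frac12\Z^2$. As $\mathsf P$ is invariant, $\fW$ acts on $\Delta$ by a character $\varsigma$ with values $\pm1$. Since $\mu$ has mass $1$ and satisfies \eqref{moments},
$$
N(\Delta)=N(\Delta\chi_4)=N(\Delta\chi_5)=8.
$$

The lines $\R\eta$ which occur in $\Delta$ form a non-empty $\fW$-stable set, and they are the edge directions of its Newton polygon. Suppose that they are just the two axes, or just the two diagonals. Then $\Delta=\pm b(t^\eta)b(t^{\eta'})$ with $\eta,\eta'$ independent, and $8=N(b)^2$, which is impossible.

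So there are at least four directions. The polygons of $\Delta\chi_4$ and $\Delta\chi_5$ have at most eight vertices, so the directions are exactly the axes and the diagonals. The polygon of $\Delta$ is therefore an octagon whose vertices form the orbit of a point $(a,b)$ with $a>b>0$. As $N(\Delta)=8$, we get $\Delta=\pm\Delta_{(a,b)}$, where $\Delta_\nu=\sum_w\varsigma(w)t^{w\nu}$. Then
$$
\pm\Delta\chi_4=\Delta_{(a+1,b)}+\Delta_{(a,b+1)}+\Delta_{(a,b-1)}+\Delta_{(a-1,b)}.
$$
The four indices have different lengths, and the first term already has $N=8$. So the other three terms vanish, and their indices lie on walls. For $(a,b+1)$ this gives $a=b+1$. For $(b+1,b-1)$ it then gives $b=1$. Finally, $\Delta_{(2,2)}=\Delta_{(2,0)}=0$ shows that $\varsigma$ is $-1$ on both classes of reflections.

Thus $\pm\Delta$ is the Weyl denominator. By Weyl's integration formula, $\mu=\frac18|\Delta|^2dt$ gives the Haar measure on the conjugacy classes of $\mathrm{USp}(4)$.

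\subsection{Independence}
Let $m$ be arbitrary again. Let $V=V_1(t_1)\cdots V_m(t_m)$ be a non-trivial irreducible character of $\mathrm{USp}(4)^m$, say with $V_1\ne1$. Take $K$ as in Lemma \ref{limit} with $D$ large. By the case $m=1$ we have $\|V_1\|=1$, so $V_1=\pm\pi$ in $\cL$ for a cuspidal $\pi$.

Suppose that $\int V\,d\mu=\langle V_1,V_2\cdots V_m\rangle$ is not zero. Then $\pi$ is a summand of a word in $t_2,\dots,t_m$. By (C), for almost all $v$ we have $V_1(t_{1,v})=\pm\phi(t_{2,v},\dots,t_{m,v})$, with $\phi$ in a finite set. As $V_1$ is not constant, this contradicts Lemma \ref{generic}. Hence $\int V\,d\mu=0$, and Theorem \ref{ST} follows from the Peter--Weyl theorem. \qed

\section{Proofs of Theorems \ref{primes} and \ref{integers}}\label{psigns}

\begin{proof}[Proof of Theorem \ref{primes}]
The conditions $\sgn\chi_4(t_i)=\varepsilon_i$ define $2^m$ open subsets of $\mathrm{USp}(4)^m$, whose union has a complement of measure zero. The centre $\{\pm1\}^m$ permutes them transitively. So each has measure $2^{-m}$ and a boundary of measure zero. Since $\lambda_{F_i}(p)=\chi_4(t_{i,p})$, the assertion follows from Theorem \ref{ST}.
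\end{proof}

\begin{proof}[Proof of Theorem \ref{integers}]
(1) We first show that the $2m$ coordinates of $t_p$ are multiplicatively independent for a set of primes of density $1$. The argument is that of Serre's theory of Frobenius tori \cite{serre}.

The coordinates lie in a number field of degree bounded independently of $p$. They are units away from $p$ and have bounded valuations above $p$. All their conjugates have absolute value $1$, because the Galois conjugates of $F_i$ also lie in $S_{k_i}^\perp(\Gamma_2)$. By Kronecker's theorem, a monomial in them is a root of unity exactly when its valuations above $p$ vanish. This is a linear system in the exponents, with bounded integer coefficients, and the roots of unity involved have bounded order. So if there is a multiplicative relation, there is one with bounded exponents. By Lemma \ref{generic} this happens only for a set of primes of density $0$.

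For any other $p$, the powers $t_p^r$ are equidistributed in $\T^m$. Expanding \eqref{hecke} in partial fractions gives $\lambda_{F_i}(p^r)=h_i(t_{i,p}^r)$, where
$$
h_i(\beta_1,\beta_2)=2\Re(c_{i,1}\beta_1+c_{i,2}\beta_2).
$$
The constants $c_{i,j}$, which depend on $p$, are non-zero because $1-p^{-1}Y^2$ has no zero on the unit circle. Now $h_i(-t)=-h_i(t)$, and $h_i$ vanishes only on a set of measure zero. So each sign pattern occurs for a set of $r$ of density $2^{-m}$.

(2) We pass from primes to integers by a mean value theorem, as in \cite{mr,rsw}. Let $\mathcal N$ be the set of all integers, or of all squarefree integers, $n\geq1$ with $\prod_i\lambda_{F_i}(n)\ne0$. For $I\subset\{1,\dots,m\}$ put
$$
f_I(n)=\mathbf 1_{\mathcal N}(n)\prod_{i\in I}\sgn\lambda_{F_i}(n).
$$
This is a multiplicative function with values in $[-1,1]$. By Wirsing's theorem \cite{wir}, it has the mean value $\prod_p(1-p^{-1})\sum_{r\geq0}f_I(p^r)p^{-r}$, which is $0$ if $\sum_p(1-f_I(p))/p$ diverges.

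By \cite[Theorem 4]{rsw}, the number of $p\le x$ with $\lambda_{F_i}(p)=0$ is $O(x/(\log x)^{1+c})$ for some $c>0$. So the sum converges for $I=\emptyset$, and $f_\emptyset$ has a mean value $\delta>0$. If $I\ne\emptyset$, Theorem \ref{primes} gives $f_I(p)=-1$ for half of the primes, so $f_I$ has mean value $0$. The characteristic function of $\{n\in\mathcal N:\mathbf s(n)=\varepsilon\}$ is
$$
2^{-m}\sum_If_I(n)\prod_{i\in I}\varepsilon_i,
$$
and its mean value is therefore $2^{-m}\delta$.
\end{proof}

\end{document}
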